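\documentclass[10pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\la}{\lessapprox}
\newcommand{\OS}{O_{\mathcal S}}
\newcommand{\Ol}{O_{\mathrm{loc}}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\sD}{\mathsf D}
\newcommand{\su}{\mathsf u}
\newcommand{\sn}{\mathsf n}
\newcommand{\se}{\mathsf e}

\title[Non-uniqueness for the Shrira equation]{Non-uniqueness in the Energy Space for the Shrira Equation}
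\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the Shrira equation, the $L^2$-critical Benjamin--Ono equation in the plane, is ill-posed in its energy space. For $0\le s<\frac12+\frac1{200}$, every datum in a dense subset of $H^s(\R^2)$ gives rise to two different solutions in $C([0,T];H^s)$. Both are strong limits of smooth solutions, so for $s\geq\frac12$ both conserve the mass and the energy. In particular, the smooth flow has no continuous extension to any open subset of $H^{\frac12}(\R^2)$, on any time interval.

The proof uses a three-wave instability of wave packets trapped by a longer wave, in the direction where the dispersion degenerates. Infinitely many unstable configurations are linked through the tails of the nonlocal dispersion, so that each one triggers the next.
\end{abstract}
\maketitle

\section{Introduction}
We consider real-valued solutions of the \emph{Shrira equation}
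\begin{equation}\label{Sh}
\partial_tu-\partial_{x_1}|\nabla_x|u+\tfrac12\partial_{x_1}(u^2)=0,\qquad x=(x_1,x_2)\in\R^2,\quad t\in\R .
\end{equation}
It models long waves in a boundary layer \cite{Shrira}, and it reduces to the Benjamin--Ono equation when $u$ does not depend on $x_2$. Its scaling preserves the $L^2$-norm. Smooth solutions conserve the \emph{mass} and the \emph{energy},
\begin{equation*}
\int_{\R^2}u^2\dd x\qquad\text{and}\qquad \frac12\int_{\R^2}\big||\nabla_x|^{\frac12}u\big|^2\dd x-\frac16\int_{\R^2}u^3\dd x .
\end{equation*}
The energy space $H^{\frac12}(\R^2)$ thus lies half a derivative above scaling.

Concerning the Cauchy problem, Hickman, Linares, Ria\~no, Rogers and Wright \cite{HLRRW} proved local well-posedness in $H^s(\R^2)$ for $s>\frac53$, and Schippa \cite{Schippa} for $s>\frac32$. With $|\nabla_x|^\alpha$ in place of $|\nabla_x|$, the result of \cite{Schippa} reaches the energy space when $\alpha>\frac53$. It is also shown in \cite{HLRRW} that the flow of \eqref{Sh} is not $C^2$. This does not prevent well-posedness: the flow of the Benjamin--Ono equation is not even uniformly continuous \cite{KT}, and yet that equation is well-posed in the whole subcritical range \cite{KLV}. The Zakharov--Kuznetsov equation ($\alpha=2$) is likewise well-posed far below its energy space \cite{Kinoshita}.

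It is therefore natural to expect \eqref{Sh} to be well-posed in $H^{\frac12}(\R^2)$, the space in which its solitary waves are studied. M\'endez and Ria\~no \cite{MR} prove the instability of the ground state conditionally on this property. They assume existence, uniqueness and continuous dependence in $H^{\frac12}(\R^2)$, for solutions that are limits of smooth ones and conserve the mass and the energy \cite[Assumption 1.4]{MR}. Our main result shows that the expectation is false.

\begin{thm}\label{main}
Let $0\le s<\frac12+\frac1{200}$. For every $u_0$ in a dense subset of $H^s(\R^2)$ there are $T>0$ and two solutions $u,\widetilde u\in C([0,T];H^s(\R^2))$ of \eqref{Sh} with $u(0)=\widetilde u(0)=u_0$ such that:
\begin{itemize}
\item[(i)] each of them is the limit in $C([0,T];H^s)$ of solutions of \eqref{Sh} in $C([0,T];H^\infty)$;
\item[(ii)] $u(t_j)\neq\widetilde u(t_j)$ along a sequence $t_j\downarrow0$.
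\end{itemize}
\end{thm}

Let us describe the mechanism. The Hessian of the dispersion relation $\omega(\xi)=\xi_1|\xi|$ degenerates on the ray $\xi_2=\sqrt2\xi_1$. Near this ray, two frequencies of size $N$ at a distance of order $M\ll N$ can have the same group velocity. A free wave of frequency $b^{-1}\ll M$, the \emph{guide}, can trap both in a moving box of width $b$, and its $H^{\frac12}$-norm is then about $MN^{-\frac32}b^{-2}$. The first trapped wave, the \emph{pump}, decays into the second, the \emph{signal}, by radiating at the difference frequency. The signal grows at the rate
\[
\Gamma\sim\|\text{pump}\|_{H^{\frac12}}^2\,\frac{M}{Nb}.
\]
If $Nb\ll M\ll N^{\frac32}b^2$, we obtain an \emph{amplifier} which is small in the energy space and as fast as we wish.

We place amplifiers of frequencies $N_1\ll N_2\ll\cdots$ far from each other. The time at which the $(j+1)$-th pump decays changes the first moment of its mass. Since $|\nabla_x|$ is nonlocal, the $j$-th amplifier feels this change, and it is tuned so that the change seeds its signal. In one solution all the pumps decay late. In the other they all decay early, each one triggered by the next, and no first cause is visible in the initial datum.

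\subsection{Applications to the Cauchy problem in the energy space}
By (i), the two solutions have constant mass, and constant energy if $s\ge\frac12$. Thus, neither the conservation laws nor approximation by smooth solutions selects a solution. Moreover, the two approximating sequences have data converging to the same limit, which gives the following.

\begin{cor}\label{ill}
Let $0\le s<\frac12+\frac1{200}$, let $\mathcal O\subset H^s(\R^2)$ be open and nonempty, and let $T_0>0$. There is no continuous map $\mathcal O\to C([0,T_0];\mathcal D'(\R^2))$ that agrees, for data in $H^\infty$, with the classical solution of \eqref{Sh} during its lifespan.
\end{cor}

Some comments on these results are in order.
\begin{itemize}
\item The well-posedness hypothesis of \cite{MR} fails in every neighborhood of the ground state, and of zero, whatever auxiliary space is used for uniqueness. This does not contradict the instability found in \cite{MR}, which concerns particular smooth data.
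\item The number $\frac1{200}$ is not optimized, and we do not decide what happens for $\frac12+\frac1{200}\le s\le\frac32$. The high frequencies of our data are located far away, so the theorem says nothing about compactly supported data.
\item Non-uniqueness through a lacunary cascade from high to low frequencies was obtained for the Navier--Stokes equations by Coiculescu and Palasek \cite{CP}; see also \cite{HQSZ} for a cascade of instabilities, and Vishik \cite{Vishik} for the link between instability and non-uniqueness. For non-unique weak solutions of periodic gKdV equations, see \cite{GMPR}.
\item The use of high order approximate solutions together with a bound on the growth rate follows Grenier \cite{Grenier}. We also use Kato's smoothing identity \cite{Kato}, the Born--Oppenheimer expansion and the Manley--Rowe relation. The reduced system \eqref{ode} is familiar from the theory of superradiance \cite{Dicke}.
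\end{itemize}

\subsection{Organization of the document}
Section \ref{S2} fixes the notation and constructs the trapped modes. Section \ref{S3} bounds the growth of perturbations of a sum of amplifiers. The amplifier is built in Section \ref{S4}. In Section \ref{S5} we link the amplifiers and deduce Theorem \ref{main}.

\section{Notation and preliminaries}\label{S2}
\begin{itemize}
\item We write $\partial_1=\partial_{x_1}$ and $D=-i\nabla$. The norm and inner product of $L^2$ are $\|\cdot\|$ and $(\cdot,\cdot)$. The \emph{spectrum} of $f$ is the support of $\widehat f(\xi)=\int e^{-ix\cdot\xi}f\dd x$.
\item $\chi$ is a smooth radial cutoff, equal to $1$ on the unit ball and to $0$ outside its double. We set $P_{\le\mu}=\chi(D/\mu)$ and $P_{>\mu}=1-P_{\le\mu}$. The smooth nondecreasing function $\kappa_0$ is $0$ on $(-\infty,-2]$ and $1$ on $[-1,\infty)$.
\item $\cN(u)=\partial_tu-i\omega(D)u+\frac12\partial_1(u^2)$. By the energy method, the problem $\cN(u)=S$ with datum and source in $H^\infty$ has a unique solution, which continues as long as its $H^4$-norm is bounded. Differentiating $\|xu\|^2$ gives
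\begin{equation}\label{weight}
\Big|\frac{d}{dt}\|xu\|\Big|\lesssim\|u\|_{H^1}+\|u\|_{L^4}^2+\|xS\|.
\end{equation}
\item When two objects $f,\widetilde f$ are compared, $\delta f=\widetilde f-f$.
\end{itemize}

\subsection{Scales and conventions}
Fix a real $u_*$ with $\widehat u_*\in C_0^\infty(\R^2\setminus\{0\})$. Fix $T\le1$ such that the solution $u^{(-1)}$ of \eqref{Sh} with datum $u_*$ is smooth on $[-T,T]$. It suffices to find $u_0$ arbitrarily close to $u_*$. Set
\[
\xi^*=\tfrac1{\sqrt3}(1,\sqrt2),\qquad \e=\tfrac13(2\sqrt2,1),\qquad \n=\tfrac13(1,-2\sqrt2),\qquad c=0.004 .
\]
Let $N_j=N_0^{B^j}$ for $j\geq-1$. To each $N=N_j$ we attach
\begin{gather*}
M=N^{0.53},\quad b=N^{-0.48},\quad \ell=N^{-0.1025},\quad \lambda=N^{-100},\quad \Gamma=e^{\sqrt{\log N}},\quad \tau=\frac{2000B\log N}{\Gamma},\\
\cE=\frac{M}{Nb^2}=N^{0.49},\quad \varepsilon=\frac{\ell}{Nb^2}=N^{-0.1425},\quad \rho=\frac{3\sqrt6\,\Gamma}{JM\ell},\quad t_-=-\frac2\Gamma,\quad t_+=\frac1\Gamma,\\
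\xi^\pm=N\xi^*\pm M\n,\qquad V=\sqrt2N\e+\frac{2M^2}{3N}\n,\qquad X=(N^{101},0).
\end{gather*}
Here $J>0$ is the absolute constant \eqref{J}. We add the index $j$ when needed. Note that $\varepsilon^2\cE=\ell^{-2}$ and $\tau_{j+1}\Gamma_j\ll1$. We use the coordinates
\[
z=x-X+Vt,\qquad y=(z\cdot\e/\ell,\ z\cdot\n/b),\qquad \eta=p\e+q\n\ \text{ (dual to $z$)}.
\]

The constants are chosen in this order: a small $\delta_0$, a large $B\ge10^6$, the number of steps in the iterations below, and a large $N_0$. We write $A\la A'$ if $A\le C_\delta N^\delta A'$ for all $\delta>0$; thus $\Gamma\la1$. The constant may depend on $B$, on the number of steps and on the order of the derivatives involved, but never on $j$ or $N_0$. Each inequality is asserted for $N_0$ large, and only finitely many are used in the end.

A quantity is \emph{negligible} if it is $O(N^{-a})$, in any given Sobolev norm, with $a$ as large as we please once the number of steps is large. We take so many steps that the negligible quantities at level $j$ are at most $N_{j+4}^{-1}$. \emph{They are omitted from identities and inequalities.}

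We call $f$ \emph{$\Lambda$-smooth} if $\|f\|_{H^r}\la\Lambda^r$ for all $r\geq 0$. Given a rate $R\in[\Gamma,N^{0.0001}]$, a function $f(t,z)$ is $\OS(A)$ if
\[
|\partial_t^l\partial_y^\alpha f|\la AR^l\langle y\rangle^{-m}\qquad\text{for all } l,\alpha,m .
\]
For functions of $t$ alone, $\OS(A)$ means $|\partial_t^lf|\la AR^l$. A function is $\Ol(A)$ if it multiplies $\OS(1)$ into $\OS(A)$. Multipliers that act on $\OS$ and are smooth on $|\eta|\le N/2$ are tacitly cut off at $|\eta|=N^{0.9}$. In all these classes, a better bound for the function itself passes to its derivatives, by the Landau--Kolmogorov inequalities. We use this for differences without further mention.

\subsection{The degenerate direction}
A direct computation gives
\begin{equation}\label{geo}
\nabla\omega(\xi^*)=\sqrt2\,\e,\qquad \nabla^2\omega(\xi^*)=\sqrt3\,\e\otimes\e,\qquad \n\cdot\nabla\omega(\xi)=\frac{(\sqrt2\xi_1-\xi_2)^2}{3|\xi|}.
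\end{equation}
In the variable $z$, the dispersion relation is $\Omega(\xi)=\omega(\xi)-V\cdot\xi$. For $|\eta|\le N/2$,
\begin{align}
\Omega(N\xi^*+\eta)&=\Omega(N\xi^*)+\frac{\sqrt3}2p^2+\frac{2q^3}{9N}-\frac{2M^2q}{3N}+O\Big(\frac{|p||\eta|^2}{N}+\frac{q^4}{N^2}\Big),\label{high}\\
\Omega(\eta)&=-\sqrt2Np+\tfrac13q|q|+O\big(|p||\eta|+M^2|q|/N\big).\label{low}
\end{align}

\subsection{Trapped modes}
By \eqref{high}, $\partial_q^2\Omega$ has opposite signs at $\xi^+$ and $\xi^-$. We need a potential that traps both. Given $\varsigma\geq0$, set
\[
\cV(y)=-\int_0^\infty\cos\Big(qy_2+\frac{q^2y_1}{3\sqrt2}\Big)\varsigma(q)\dd q,\qquad \cV_l=\partial_{y_1}^l\cV(0,\cdot).
\]
Then $\cV(-y)=\cV(y)$, $\cV_0$ is even and $\cV_1$ is odd.

\begin{lem}\label{trap}
There is $0\le\varsigma\in C_0^\infty(0,\infty)$ such that the operators $\frac23D^2\pm\cV_0$ on $\R$ have normalized ground states $\gamma_\pm>0$ of negative energy and, if $\mathsf R_\pm\geq0$ are their reduced resolvents,
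\[
\varkappa_\pm:=\tfrac12(\cV_2\gamma_\pm,\gamma_\pm)\mp(\mathsf R_\pm\cV_1\gamma_\pm,\cV_1\gamma_\pm)>0 .
\]
\end{lem}
\begin{proof}
For $\varsigma=qe^{-q}$, the function $\cV_0=(y_2^2-1)/(1+y_2^2)^2$ is maximal exactly at $\pm\sqrt3$. The function $\cV_1$ is a multiple of $\operatorname{Im}(1-iy_2)^{-4}$, which is nonzero there. Hence some truncation $\varsigma_0\in C_0^\infty(0,\infty)$ of $qe^{-q}$ has $\cV_1\neq0$ at all global maxima of $\cV_0$. Take $\varsigma=\nu\varsigma_0$ with $\nu\to\infty$.

The density $\gamma_-^2$ concentrates at these maxima. By the Cauchy--Schwarz inequality and the ground state representation,
\[
(\mathsf R_-\cV_1\gamma_-,\cV_1\gamma_-)\ge\frac{3\|\cV_1\gamma_-\|^4}{2\|\cV_1'\gamma_-\|^2}\gtrsim\nu^2 .
\]
Since $\cV_2=O(\nu)$, we get $\varkappa_->0$.

Let $m_l=\int q^l\varsigma_0\dd q$. The only global minimum of $\cV_0$ is at $0$, and $\cV_0''(0)=\nu m_2$. By the harmonic approximation \cite{Simon} and Agmon decay, the spectral gap and $\|y_2\gamma_+\|^2$ are asymptotic to their values for $\frac23D^2+\frac12\nu m_2y_2^2$. Thus $\|y_2\gamma_+\|^2/\text{gap}=(1+o(1))/(2\nu m_2)$. As $|\cV_1|\le\nu m_3|y_2|/(3\sqrt2)$ and $\cV_2(0)=\nu m_4/18$, we obtain $\varkappa_+\ge\frac\nu{36}(m_4-m_3^2/m_2+o(1))>0$.
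\end{proof}

We fix this $\varsigma$ and define, for numbers $\vartheta_\pm$ to be chosen,
\[
L_\pm f=\big(\Omega(\xi^\pm+D)-\vartheta_\pm\big)f+\frac{\sqrt3\,\cE}{N}(\xi^\pm+D)_1\big(\cV(\varepsilon y_1,y_2)f\big).
\]

\begin{lem}\label{modes}
There are positive Schwartz functions $\Phi^0_\pm(y)$, independent of $N$ and normalized in $L^2(\mathrm dy)$, real numbers $\vartheta_\pm=\Omega(\xi^\pm)+O(\cE)$, and $\Phi_\pm=\Phi_\pm^0+\OS(N^{-0.04})$ such that $L_\pm\Phi_\pm=0$. There are also linear maps $\mathsf G_\pm,\pi_\pm$ such that, for $f=\OS(1)$,
\[
L_\pm\mathsf G_\pm f+(\pi_\pm f)\Phi_\pm=f,\qquad \mathsf G_\pm f=\OS(\ell^2),\qquad \pi_\pm f=\int f\Phi_\pm^0\dd y+\OS(N^{-0.04}).
\]
\end{lem}
\begin{proof}
Suppose that a symmetric operator has a one-dimensional kernel in the Schwartz class, and a continuous inverse on the orthogonal complement in that class. For a perturbation of size $N^{-\delta}$, the truncated Rayleigh--Schr\"odinger and Neumann series then solve the eigenvalue problem and the inhomogeneous problem up to negligible errors. We use this twice. All our operators commute with $f\mapsto\overline{f(-y)}$, so the eigenvalues obtained are real and the eigenfunctions are invariant.

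By \eqref{high}, up to an additive constant,
\[
\ell^2L_\pm=\varepsilon^{-2}\mathsf h+\varepsilon^{-1}y_1\cV_1+\tfrac{\sqrt3}2D_{y_1}^2+\tfrac12y_1^2\cV_2+O(N^{-0.04}),\qquad \mathsf h=\pm\tfrac23D_{y_2}^2+\cV_0+\frac{2D_{y_2}^3}{9Mb}.
\]
The largest error is $\ell M^2/N=N^{-0.0425}$. Since $Mb=N^{0.05}$, the operator $\mathsf h$ has an eigenfunction $\gamma=\gamma_\pm+O(N^{-0.05})$. We subtract its eigenvalue from $\mathsf h$. Let $\mathsf P$ be the orthogonal projection onto $\gamma$ in the variable $y_2$. As $|\gamma|^2$ is even, $\mathsf P\cV_1\mathsf P=0$. Hence, with $\mathcal J=\mathsf P+\varepsilon(1-\mathsf P)$,
\[
\mathcal J\ell^2L_\pm\mathcal J=\mathsf h_0+y_1(\mathsf P_0\cV_1+\cV_1\mathsf P_0)+\mathsf P_0\big(\tfrac{\sqrt3}2D_{y_1}^2+\tfrac12y_1^2\cV_2-E\big)\mathsf P_0+O(N^{-0.04}).
\]
Here $\mathsf h_0,\mathsf P_0$ are the limits of $\mathsf h,\mathsf P$, and $E$ is an affine function of $\vartheta_\pm$. Eliminating the range of $1-\mathsf P_0$ reduces the main part to the oscillator $\frac{\sqrt3}2D_{y_1}^2+\varkappa_\pm y_1^2-E$.

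We perturb from its Gaussian ground state $g_\pm$, and set $\Phi_\pm^0=g_\pm(y_1)\gamma_\pm(y_2)$. We let $\Phi_\pm$ be $\mathcal J$ applied to the resulting null function. Finally, we solve $\mathcal J\ell^2L_\pm\mathcal Jv+(\pi_\pm f)\mathcal J\Phi_\pm=\mathcal Jf$ and put $\mathsf G_\pm f=\ell^2\mathcal Jv$.
\end{proof}

\section{Local smoothing and stability}\label{S3}
The gradient of an amplifier will be of size $N\sqrt\rho\geq N^{0.78}$. We show that perturbations nevertheless grow at a rate $O(\Gamma)$, and only while the pump is present.

\begin{defn}
A real function $u$ is \emph{$n$-admissible} on an interval $I\subset[-1,1]$ if $u=g+\sum_{1\le j\le n}\Pi_j$, where $\|\langle\xi\rangle\widehat g(t)\|_{L^1}\le K$ and, with the parameters of level $j$,
\[
\Pi_j=\operatorname{Re}\sum_{l\text{ odd}}e^{i(N\xi^*+lM\n)\cdot x}p_l,\qquad |p_l|\le K\sqrt\rho\,\beta_l(t)\langle y\rangle^{-20}.
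\]
Here $|l|$ is bounded in terms of the number of steps, and $p_l$ has spectrum in $|\eta|\le2\sqrt N$. We set $\beta_{-1}=1$, $\beta_1(t)=1$ for $t\le\tau$, and $\beta_l(t)=N^{-c/2}$ in all other cases. The constant $K$ depends only on $u^{(-1)}$.
\end{defn}

Let $m_0(\xi)\sim\langle\xi\rangle^{-1}$ be a smooth even symbol of order $-1$ with $m_0=1/|\xi_1|$ for $|\xi|\geq1$, $|\xi_2|\le4|\xi_1|$. This cone contains $\xi^*$ and $\n$ in its interior. For $\Lambda\ge N_n^2$ and $r\geq0$, let $m\sim m_0\langle\xi/\Lambda\rangle^{2r}$ be a smooth even symbol equal to $m_0$ for $|\xi|\le\Lambda$. Put $\|v\|_r=\|m(D)^{\frac12}v\|$.

\begin{prop}\label{stab}
Let $u$ be $n$-admissible on $I$, with spectrum in $|\xi|\le2\Lambda$. Let $v\in C(I;H^\infty)$ solve
\[
\partial_tv-i\omega(D)v+\partial_1(uv+\tfrac\iota2v^2)=f,\qquad \iota\in\{0,1\},\quad \iota\|v\|_{H^4}\le\Lambda^{-2}.
\]
Then, for any $t_0\in I$,
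\[
\sup_I\|v\|_r\le C_r\,\cG\big(\|v(t_0)\|_r+\sup_I\|f\|_r\big),\qquad \cG=\exp\Big(C\sum_{1\le j\le n}\Gamma_j|I_j|\Big),
\]
where $I_j=I\cap(-\infty,\tau_j]$ and $C$ depends only on $K$.
\end{prop}
\begin{proof}
\emph{Step 1: reduction.} Let $\delta>0$ be small in terms of $K$. By subdivision, we may assume that $|I|\le\delta/C_r$ and $\sum\Gamma_j|I_j|\le\delta$. We normalize $\sup\|v\|_r+\sup\|f\|_r=1$, and must show that $\|v\|_r^2$ varies by at most $\frac18$. The interval contains at most one of $\tau_1,\dots,\tau_n$, and the $\Gamma_j$ are lacunary, so $\sum(\Gamma_j|I_j|)^{\frac12}\lesssim\delta^{\frac12}$.

Let $\mathsf s(\xi)=\xi_1m(\xi)$. The form $(m(D)v,\partial_1(uv))$ has the kernel $\widehat u(\xi-\xi')(\mathsf s(\xi)-\mathsf s(\xi'))$, up to a constant. We have
\[
|\mathsf s(\xi)-\mathsf s(\xi')|\lesssim_r\langle\xi-\xi'\rangle\sqrt{m(\xi)m(\xi')}\quad\text{if }|\xi-\xi'|\lesssim\Lambda\text{ or }|\xi|\sim|\xi'|,
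\]
and $|\mathsf s(\xi')|\lesssim_r\langle\xi\rangle\sqrt{m(\xi)m(\xi')}$ if $|\xi'|\le|\xi|$. Therefore $g$, and $v^2$ after symmetrization, contribute $O_r(|I|)$, and so does $f$. It remains to prove that
\begin{equation}\label{goal}
\int_I|(m(D)v,\partial_1(\Pi_jv))|\dd t\le C(\Gamma_j|I_j|)^{\frac12}+C_rN_j^{-c/4}.
\end{equation}
We fix $j$ and drop it. We treat $I_j$ and $I\setminus I_j$ separately, calling either of them $I$.

\emph{Step 2: localization.} Let $v'=\chi((x-X)/N^2)v$. The decay of $\Pi$ shows that replacing $v$ by $v'$ in \eqref{goal} costs $O_r(N^{-1})$. Moreover,
\[
\partial_tv'-i\omega(D)v'+\partial_1((g+\Pi)v')=f_1+f_2,\qquad \|f_1\|_r\lesssim1,\quad \|\langle D\rangle^{-1}f_2\|_r\lesssim_rN^{-2}.
\]
Here $f_2$ contains the commutators with the cutoff, the other $\Pi_i$, and the quadratic term.

We cover frequency space by balls $A$ with bounded overlap. There are four \emph{core} balls of radius $N^{0.52}$, centered at $\pm\xi^+$ and $\pm\xi^-$. There is a ball of radius $d_A=N^{0.2}$ centered at $0$. Every other ball has radius $c''d_A$, where $d_A$ is its distance to these five points. Let $L_A=\sup_A|\xi|$, and fix $c''\ll c'\ll1$. A non-core ball is \emph{low} if $L_A\le c'N$, \emph{near} if it is within $c'N$ of a core ball, and \emph{far} otherwise.

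With a subordinate partition of unity, set $v_A=\psi_A(D)m(D)^{\frac12}v'$. Let $\sn_A$ be the supremum of $\|v_A\|_{L^2(I\times\mathsf Q)}$ over all translates $\mathsf Q$, in the variable $z$, of the box $\{|y_1|,|y_2|\le1\}$. Then $\sum\sn_A^2\lesssim|I|$. Multipliers with integrable kernels are bounded in this norm. Write $A\sim A'$ if $A-A'$ meets the spectrum of $\Pi$. Such a pair contributes to \eqref{goal} at most
\begin{equation}\label{pair}
C\sqrt\rho\,\min\big(\sqrt{L_AL_{A'}},N\big)\,\sn_A\sn_{A'}.
\end{equation}
For $L_A\gg N$ we used the mean value theorem on $\mathsf s$. The constant depends on $r$ only if $L_A\gtrsim\Lambda$.

\emph{Step 3: Kato's identity.} On the double of a non-core ball, one of $\e\cdot\nabla\Omega$ and $\n\cdot\nabla\Omega$ has constant sign and modulus $\gtrsim\mathsf v_A$, where $\mathsf v_A$ is as follows.
\begin{itemize}
\item For low balls, $\mathsf v_A=N$, in the direction $\e$.
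\item For far balls, $\mathsf v_A=L_A$, since by \eqref{geo} $\nabla\omega=\sqrt2\e$ only at $\pm\xi^*$.
\item For near balls, write $\pm\xi=N\xi^*+p\e+q\n$. If $|p|\geq d_A/10$, then $\mathsf v_A=d_A$ in the direction $\e$. Otherwise $\mathsf v_A=d_A^2/N$ in the direction $\n$, because $\n\cdot\nabla\Omega=\frac{(p+\sqrt2q)^2}{3|\xi|}-\frac{2M^2}{3N}$.
\end{itemize}
Let $\mathsf w=\ell$ for the direction $\e$ and $\mathsf w=b$ for $\n$. We claim that
\begin{equation}\label{kato}
\frac{\mathsf v_A}{\mathsf w}\sn_A^2\lesssim\frac{L_A}{d_A}+\mathsf T_A+\frac{L_A}{N^2}e_A+\sqrt\rho\sum_{A'\sim A}\sqrt{L_AL_{A'}}\,\sn_A\sn_{A'},\qquad \sum_Ae_A\lesssim_r1 .
\end{equation}
Here $\mathsf T_A=\mathsf w^{-3}/L_A$, except that $\mathsf T_A=\ell^{-2}$ for the ball centered at $0$.

Take an even real Schwartz function with spectrum in $[-1,1]$ which is at least $1$ on $[-1,1]$. Let $\zeta$ be any translate of its dilation by $\mathsf w$, regarded as a function of the chosen coordinate of $z$. Let $\Theta$ be a primitive of $\zeta^2/\mathsf w$ with $|\Theta|\lesssim1$. We differentiate $\int\Theta|v_A|^2\dd z$.

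The Fourier kernel of $i[\Omega(D),\Theta]$ is that of $\Theta'$ times a difference quotient of $\Omega$. Taylor expansion about the midpoint shows that, on $A$, this operator equals $\mathsf w^{-1}\zeta\,\partial\Omega(D)\,\zeta$ up to an operator of norm $O(\mathsf T_A)$. The first order term cancels by symmetry; for the ball at $0$ we only use that $\nabla^2\omega$ is bounded. This gives the left side of \eqref{kato}.

The mean value theorem, applied to $\xi_1\psi_Am^{\frac12}$, shows that the term with $g$ is $g\partial_1v_A$ plus $O_r(L_A/d_A)$ in $L^2$. After integration by parts we are left with $\int\partial_1(\Theta g)|v_A|^2$. The part with $\Theta'$ is absorbed, since $\mathsf v_A\gtrsim N^{0.04}$, and the other part is bounded. The terms $f_2$ and $\Pi$ give the last two terms of \eqref{kato}.

\emph{Step 4: size of $\sn_A$.} Recall that $\rho\ell\la1/M$ and $\sqrt\rho\,\ell\la N^{-0.316}$. Each ball has $O(\log N)$ partners. Using only $\sum\sn_{A'}^2\lesssim1$ in \eqref{kato}, we find
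\begin{align}
\sqrt{\rho NL_A}\,\sn_A&\la\big(\max(L_A,N^{0.52})/M\big)^{\frac12}+L_A/M&&\text{for low balls},\label{nlow}\\
\sn_A&\la\sqrt\rho\,\ell&&\text{for low and far balls}.\label{nfar}
\end{align}
Bounds for far balls hold in $\ell^2(A)$. If $A$ is near, its partners are low or far, so $\sqrt\rho\sum\sqrt{NL_{A'}}\,\sn_{A'}\la N/M=N^{0.47}$. Also $L_A/d_A+\mathsf T_A\lesssim N^{0.48}$. Hence \eqref{kato} gives $\sn_A\la N^{0.5}/d_A+N^{0.99}/d_A^2$ in the direction $\n$, and $\sn_A\la N^{0.45}/d_A$ in the direction $\e$. Thus
\begin{equation}\label{nnear}
\sn_A\la N^{0.5}/d_A\qquad\text{for near balls}.
\end{equation}
Call a far ball \emph{exceptional} if it has a partner within $N^{0.8}$ of a core ball. It then lies within $O(c''N)$ of $\pm2N\xi^*$. All partners of the other far balls have $\sn_{A'}\la N^{-0.3}$, so that
\begin{equation}\label{ngood}
\sn_A\la N^{-0.52}\qquad\text{for non-exceptional far balls}.
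\end{equation}

\emph{Step 5: conclusion.} We insert these bounds in \eqref{pair}.
\begin{itemize}
\item A far--far or far--low pair contains a non-exceptional far ball. These pairs contribute $\la N^{0.47-0.52}$.
\item In a near--low pair, $L_{A'}\lesssim d_A+M$. It contributes $\la(1+d_A/M)N^{0.5}/d_A\lesssim N^{-0.02}$.
\item Suppose a near or core ball $A$ is paired with a far ball. If the latter is within $O(c'N)$ of $\pm2N\xi^*$, then $\mathsf s(\xi)=\mathsf s(\xi')$ and there is no contribution. Otherwise $d_A\sim N$, and we get $\la N^{0.47-0.5}$.
\end{itemize}
Only core--low pairs remain. By symmetry, $\xi$ is close to $\xi^\pm$ and $\xi'=(\pm1-l)M\n+O(N^{0.52})$. By \eqref{nlow}, such a pair contributes $\la\sup\beta_l$, and $\la N^{-0.005}$ if $l=\pm1$ with the matching sign. For $l=-1$ and $\xi$ close to $\xi^+$, we have again $\mathsf s(\xi)=\mathsf s(\xi')$.

The last case is $l=1$, $\xi$ close to $\xi^-$, and $t\le\tau$. We apply \eqref{kato} to the low ball $A'$, merging all its partners into one piece of frequency $\sim N$. This gives $\sn_{A'}\lesssim(\ell/N)^{\frac12}(1+(\Gamma|I|)^{\frac12})$, with a constant depending only on $K$. Then \eqref{pair} is $\lesssim(\rho M\ell|I|)^{\frac12}\sim(\Gamma|I|)^{\frac12}$, which proves \eqref{goal}.
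\end{proof}

Since $\Gamma_j\tau_j=2000\log N_{j+1}$, on intervals in $[0,1]$ we have
\begin{equation}\label{C1}
\cG\le N_{i+1}^{C_1},
\end{equation}
where $i\le n$ is the largest level with $|I_i|>0$ and $C_1=C_1(K)$. We take $B\geq2C_1$.

\begin{cor}\label{approx}
Let $\Lambda\geq N_n^2$. Let $Z$ be $n$-admissible and $\sqrt\Lambda$-smooth on $I$, let $u^0$ be $\Lambda$-smooth, and let $S$ have spectrum in the unit ball. Suppose that $\cG\le N_{n+2}$ and
\[
\se:=\|u^0-Z(t_0)\|_{H^4}+\sup_I\|\cN(Z)-S\|_{H^4}\le\Lambda^{-8}\cG^{-1}.
\]
Then the solution of $\cN(u)=S$, $u(t_0)=u^0$, exists on $I$ and $\|u-Z\|_{H^4}\le\Lambda^5\cG\se$. It is $\Lambda$-smooth, with constants that depend only on those of $u^0$.
\end{cor}
\begin{proof}
Replacing $Z$ by $P_{\le\Lambda}Z$ is a negligible change. Apply Proposition \ref{stab} to $v=u-Z$ with $r=\frac92$, and use $\|v\|_r\lesssim\|v\|_{H^4}\lesssim\Lambda^{\frac92}\|v\|_r$ and a continuity argument. The source for $v$ has spectrum in $|\xi|\le4\Lambda$, so larger $r$ give $\|u\|_{H^r}\lesssim_r\cG\Lambda^{r+1}$. Interpolation with the $L^2$ bound gives the last claim.
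\end{proof}

\section{Construction of the amplifier}\label{S4}
We work at one level, for $t_-\le t\le1$, and put $\kappa(t)=\kappa_0(\Gamma t)$. Let $\theta_\pm=\xi^\pm\cdot z+\vartheta_\pm t$. We look for a finite sum
\[
U=\sum_{k\in\mathbb Z^2}e^{i(k_1\theta_++k_2\theta_-)}u_k(t,z),\qquad u_{-k}=\overline{u_k}.
\]
We write $\su$ for the same sum with $\theta_\pm$ as independent variables, and $[\,\cdot\,]_k$ for Fourier coefficients in $\theta$. Set
\[
\xi^k=k_1\xi^++k_2\xi^-,\quad \partial^k=i(\xi^k+D)_1,\quad \Omega_k(\eta)=\Omega(\xi^k+\eta)-k_1\vartheta_+-k_2\vartheta_-,\quad [k]=k_1+k_2.
\]
The harmonic $k$ is \emph{long} if $[k]=0$, and \emph{short} otherwise. The pump, the signal and the radiated wave correspond to $k^+=(1,0)$, $k^-=(0,1)$ and $k^*=(1,-1)$.

\subsection{Long waves}
For long $k$ we have $\xi^k=2k_1M\n$, and $\Omega_k=-\sqrt2Np+O(M^2)$ for $|\eta|\lesssim M$. We write $f=O_k(A)$ if, for all $l,\alpha,m$,
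\[
|\partial_t^l\partial_\eta^\alpha\widehat f\,|\la AR^l\nu_\alpha\,\frac{Nb}{\langle\Omega_k(\eta)\rangle}\langle(\ell p,bq)\rangle^{-m},\qquad \nu_0=1,\quad\nu_\alpha=N\lambda^{1-|\alpha|}\ \ (\alpha\neq0).
\]
Integrating first in $p$, we get $\|\widehat f\|_{L^1}\la A$, $f=\Ol(A)$, and $\|f\|+N^{-1}\|zf\|\la A\sqrt{Nb}$. Also, $f$ is negligible for $|z|\geq N^{100.1}$. Define
\[
\cD_kf=\big(1-\chi((\xi^k+D)/\lambda)\big)\int_{t_-}^te^{i(t-t')\Omega_k(D)}\kappa(t')f(t')\dd t'.
\]
The guide is the real free wave $G=O_0(\cE/N)$ given by
\[
\widehat G(t,\eta)=\pi\sqrt6\,\cE b\,\varsigma(b|q|)\chi(\ell p)\,\widehat\chi(\Omega(\eta))e^{it\Omega(\eta)}.
\]
To evaluate it, change variables from $p$ to $\Omega$. By \eqref{low}, $|\partial_p\Omega|=\sqrt2N(1+O(N^{-0.52}))$ and $p=q|q|/(3\sqrt2N)+O(N^{-0.46}\langle\Omega\rangle)$. Therefore
\begin{equation}\label{guide}
G=-\frac{\sqrt3\,\cE}{N}\cV(\varepsilon y_1,y_2)+\Ol(N^{-1.03}).
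\end{equation}

\begin{lem}\label{long}
Let $k,k'$ be long. Set $M_0=1/b$, and $M_k=M$ for $k\ne0$.
\begin{itemize}
\item[(i)] If $f=\OS(1)$, then $\cD_k\partial^kf=O_k(RM_k\ell/N)$.
\item[(ii)] If $f=O_{k'}(1)$ and $f'=O_{k-k'}(1)$, then $\cD_k\partial^k(ff')=O_k(RM_k)$.
\item[(iii)] If $k\neq0$ and $f=O_k(1)$, then $\cD_k\partial^k(Gf)=O_k(RN^{-0.99})$.
\item[(iv)] $\cD_0\partial_1(G^2)=O_0(RN^{-1.02})$.
\item[(v)] If $k\neq0$ and $f=\OS(1)$, then $\cD_kf=\frac{\ell}{\sqrt2N}\big(\kappa\int_{-\infty}^{y_1}f\dd y_1+\Ol(N^{-0.02})\big)$.
\end{itemize}
\end{lem}
\begin{proof}
Time derivatives pass onto $\kappa f$, and one integration by parts in $t'$ gains $R\langle\Omega_k\rangle^{-1}$. Thus $\cD_kf=O_k(RA)$ whenever $|\widehat f|\la ANb$, with the weights and derivatives in the definition. Derivatives in $\eta$ that fall on $e^{i(t-t')\Omega_k}$, or on $\eta_1(1-\chi(\eta/\lambda))$, are covered by $\nu_\alpha$. This gives (i) and (ii), since there $|\widehat f|\la\ell b$ and $|\widehat{ff'}|\la Nb$.

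In (iii), $\widehat G(\eta')$ is concentrated on the curves $\Omega(\eta')=O(N^\delta)$. Along them, the $q'$-derivative of $\Omega_k(\eta-\eta')$ has size $M$, because $\n\cdot\nabla\omega(\xi^k)=\frac43|k_1|M\gg1/b$. Hence $|\widehat{Gf}|\la\cE b\cdot Nb/(NM)$, and $\cE b/N=N^{-0.99}$.

For (iv), write the curve $\Omega=0$ as $p=\mathsf p(q)$ for $|q|\sim1/b$. The function $\mathsf p$ is odd, and $N\mathsf p''\sim1$ for $q>0$. Then $|\widehat{G^2}(\eta)|\la(\cE b)^2N^{-1}|\mathsf E|$, where
\[
\mathsf E=\{q':N|\mathsf p(q')+\mathsf p(q-q')-p|\le N^\delta\}.
\]
The part of $\mathsf E$ where $q'$ and $q-q'$ have the same sign has measure $\la1$, by the second derivative test. Where the signs differ, the first derivative has size $|q|$, so the measure is $\la\min(1/|q|,1/b)$; there we also have $|\eta_1|\la|q|+1/N$. Hence $|\eta_1\widehat{G^2}|\la(\cE b)^2/(Nb)=Nb(\cE/N)^2$.

For (v), split the integral at $t-t'=s_0:=N^{0.01}\ell/N$. For $t-t'\le s_0$, the propagator is the translation by $\sqrt2N(t-t')\e$, up to an error $\la s_0M^2$. This gives the main term, with an error $s_0^2M^2=N^{-0.0225}\ell/N$. The remaining part is negligible for $|y_1|\le N^{0.005}$, by non-stationary phase in $p$.
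\end{proof}

\subsection{The reduced system}
Fix $0\le\varphi_0\in C_0^\infty(\frac14,\frac12)$, $\varphi_0\not\equiv0$. Set $\varphi(t)=\delta_0\varphi_0(\Gamma t)$ and $h=\dot\varphi-\Gamma\sin\varphi\cos\varphi$. The amplitudes $a=(a_+,a_-)$ of the pump and the signal will solve
\begin{equation}\label{ode}
\dot a_+=-\kappa\Gamma|a_-|^2a_+-ha_-+\cR_+,\qquad \dot a_-=\kappa\Gamma|a_+|^2a_-+ha_++\cR_- .
\end{equation}
Let $\sigma\in\mathbb C$ be zero or satisfy $N^{-1000B}\le|\sigma|\le N^{-100B}$. The function
\[
a^\sigma=\frac{(\cos\varphi,\ \sin\varphi+\sigma e^{\Gamma t})}{\sqrt{1+|\sigma|^2e^{2\Gamma t}}}
\]
solves \eqref{ode} with $\cR=\OS(N^{-1})$. Thus the pulse $h$ creates a signal and removes it again, and the seed $\sigma$ then decides when the pump decays. Define $T_\sigma$ by $|\sigma|e^{\Gamma T_\sigma}=\delta_0$ if $\sigma\neq0$, and $T_\sigma=1$ if $\sigma=0$. We impose
\begin{equation}\label{bc}
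a_+(t_-)=1,\qquad a_-(T_\sigma)=a_-^\sigma(T_\sigma).
\end{equation}
When two solutions are compared, we put $\sD(t)=\sup\{|\delta a(t')|:t'\le\max(t,0)\}$.

\begin{lem}\label{odelem}
Let $a,\widetilde a$ solve \eqref{ode} and \eqref{bc} with parameters $|\widetilde\sigma|\le|\sigma|$. Suppose that they stay within $N^{-c/2}$ of $a^\sigma$ and $a^{\widetilde\sigma}$, and let $\se\geq0$.
\begin{itemize}
\item[(i)] If $0\le t_*\le t_+$ and $|\delta\cR(t)|\lesssim N^{-c/2}\sD(t)+\se$ for $t\le t_*$, then $\sD(t_*)\lesssim|\delta a_-(t_-)|+\se$.
\item[(ii)] If $|\delta\cR(t)|\lesssim N^{-c/2}\sD(\max(t,t_+))+\se$ for $t\le T_\sigma$, then, with $\alpha=\delta a_-(T_\sigma)\exp(-\int_{t_-}^{T_\sigma}\kappa\Gamma)$,
\[
\sD(t)\lesssim|\alpha|e^{\Gamma t}+\se\quad(t\le T_\sigma),\qquad |\delta a_-(t_-)-\alpha|\lesssim\delta_0|\alpha|+\se .
\]
\item[(iii)] If $\widetilde\sigma=\sigma$ and the hypothesis of (ii) holds up to a time $t_*\geq T_\sigma$, then $\sD(t_*)\lesssim_{\delta_0}\se$.
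\end{itemize}
Moreover, the linearization of \eqref{ode}, \eqref{bc} at $a^\sigma$ has a solution operator which is bounded on $\OS$.
\end{lem}
\begin{proof}
Up to $T_\sigma$, the signals and the deviations of the pumps from $1$ are $\lesssim\delta_0(\mathbf 1_{[0,t_+]}+e^{\Gamma(t-T_\sigma)})+N^{-c/2}$. Hence
\[
|\delta\dot a_+|+|\delta\dot a_--\kappa\Gamma\delta a_-|\lesssim\beta(t)|\delta a|+|\delta\cR|,\qquad \int\beta\dd t\lesssim\delta_0 .
\]
Integrating forward gives (i). For (ii), we integrate $\delta a_+$ forward from $t_-$ and $\delta a_-$ backward from $T_\sigma$, and absorb the right side in $\sup|\delta a|/(|\alpha|e^{\Gamma t}+\se)$. In (iii) we have $\alpha=0$. After $T_\sigma$ the pump decays like $e^{-\Gamma(t-T_\sigma)}$, up to $N^{-c/2}$, so $|\delta\dot a_++\Gamma\delta a_+|+|\delta\dot a_-|$ obeys the same bound with $\int\beta\lesssim_{\delta_0}1$. Gronwall's inequality concludes. The same estimates give a convergent Neumann series for the linearized problem, and time derivatives follow from the equation.
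\end{proof}

\subsection{The profile system}
Set
\begin{equation}\label{J}
J=\int\Big(\int\Phi_+^0\Phi_-^0\dd y_1\Big)^2\dd y_2 .
\end{equation}
The radiated wave and the incoming pulse are
\[
W=-\frac{2iM\rho}{3}\cD_{k^*}\big(a_+\overline{a_-}\,\Phi_+^0\Phi_-^0\big),\qquad H=-\frac{i\sqrt6}{J\ell}P_{\le\sqrt N}\int_\R e^{i(t-t')\Omega_{k^*}(D)}h(t')\Phi_+^0\Phi_-^0\dd t'.
\]
Both are $O_{k^*}(R/N)$. The proof of Lemma \ref{long}(v), applied on both sides of $t'=t$, gives
\begin{equation}\label{Hloc}
H=-\frac{i\sqrt3\,h(t)}{JN}\int_\R\Phi_+^0\Phi_-^0\dd y_1+\Ol(N^{-1.02}).
\end{equation}

An \emph{external field} is a real function $F$ with spectrum in $|\xi|\le2N^{-99}$ and $\|\partial_t^lF\|\la R^lN^{-198}$. Put $\mathsf q_k=-\partial^k[\frac12\su^2+F\su]_k$. The profile system is
\begin{equation}\label{prof}
\partial_tu_k-i\Omega_k(D)u_k=\mathsf q_k\quad(k\text{ short}),\qquad u_k=G_k+\cD_k\mathsf q_k\quad(k\text{ long}),
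\end{equation}
where $G_0=G$, $G_{k^*}=H$, $G_{-k^*}=\overline H$, and $G_k=0$ otherwise. Its solutions satisfy
\begin{equation}\label{Ueq}
\cN(U)+\partial_1(FU)=-S\quad\text{for }t\geq-t_+,\qquad S:=\kappa P_{\le\lambda}\mathsf q_0 .
\end{equation}
For $[k]\geq0$, and up to conjugation, we write
\begin{align*}
u_{k^\pm}&=\sqrt\rho\,(a_\pm\Phi_\pm+N^{-0.1}r_{k^\pm}),& u_{k^*}&=H+W+N^{-1.005}r_{k^*},\\
u_k&=\sqrt\rho\,N^{-0.1}r_k\quad(\text{other }k\text{ with }[k]=1),& u_k&=G_k+N^{-1.005}r_k\quad(\text{other long }k),\\
u_k&=\sqrt\rho\,N^{-1}r_k\quad([k]\geq2).
\end{align*}
The size of $r_k$ is measured in $\OS$ for short $k$, and in $O_k$ for long $k$.

\begin{prop}\label{block}
Given $F$ and $\sigma$, the system \eqref{prof}, \eqref{bc} is solved by iterating a map which preserves the set where $(a-a^\sigma,r)$ has size $N^{-c}$, and contracts distances there by $N^{-c}$. The amplitudes solve \eqref{ode}. The solution, called an \emph{amplifier}, has the following properties.
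\begin{itemize}
\item[(i)] $U$ is $N$-smooth, $\|U\|\la N^{-0.25}$, $\|(x-X)U\|\la N$, and $\|U\|_{H^s}\la N^{s-0.505}$ for $s\geq\frac12$. Moreover, $|\partial_t^l\widehat S|\la R^l|\xi|$ and $\|S\|\la\lambda^2$. Both $U$ and $S$ are negligible for $|x-X|\geq N^{100.5}$.
\item[(ii)] $U=g+\Pi$, with $\Pi$ as in the definition of admissibility and $\|\langle\xi\rangle\widehat g\|_{L^1}\le N^{-0.02}$. If $\sigma=0$, this holds for $t\le\tau$.
\item[(iii)] For two amplifiers and $t\geq0$, let $\mathsf F(t)=\sup_{t'\le t}\|\delta F\|$. Then, on $[t_-,t]$, $\delta r$ has size $\sD(t)+\mathsf F(t)$, and
\[
|\delta\cR|\le N^{-c/2}\sD(t)+\mathsf F(t),\qquad \|\delta U\|+N^{199}\|\delta S\|\le\sD(t)+\mathsf F(t).
\]
\item[(iv)] If $\sigma=0$, every $u_k$ with $k_2\neq0$ is negligible at $t=t_+$ for $|z|\le N^{0.9}$.
\end{itemize}
\end{prop}
\begin{proof}
Let $a$ and $r$ have size $1$. We rewrite \eqref{prof} as $r=\mathcal T(a,r,F)$ together with \eqref{ode}, and show that $\mathcal T$ and $\cR$ have size $N^{-c}$. We omit factors $R^3$, for which there is room. The terms containing $F$ are bounded by $N^{-90}\|F\|$, since $\|\widehat F\|_{L^1}\lesssim N^{-99}\|F\|$.

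\emph{Long harmonics.} The equation gives $r_k$ directly, and Lemma \ref{long} bounds the contributions to $\cD_k\mathsf q_k$. The term $G^2$ gives $N^{-1.02}$. The product of $G$ with another long wave gives $N^{-1.035}$. Two other long waves give $N^{-1.47}$. Two short waves give $N^{-1.04}$, once $W$ is subtracted when $k=k^*$. Thus the new $r_k$ has size $N^{-0.015}$.

\emph{Non-resonant short harmonics.} If $[k]=1$ and $l=k_1-k_2\neq\pm1$, then \eqref{high} yields
\[
\Omega_k(0)=\tfrac29(l^3-l)M^3/N+O(\cE),\qquad \Omega_k(D)-\Omega_k(0)=O(M^2/(Nb))\ \text{ on }\OS .
\]
If $[k]\ge2$, then $\Omega_k(0)\sim([k]^2-[k])N^2$ and $\Omega_k(D)-\Omega_k(0)=O(N/b)$. In both cases we solve for the term $\Omega_k(0)u_k$. The new $r_k$ has size $N^{-0.05}$.

\emph{Pump and signal.} By \eqref{guide}, the equation for $k=k^\pm$ reads
\[
\dot a_\pm\Phi_\pm-iN^{-0.1}L_\pm r_{k^\pm}=f_\pm,
\]
where
\[
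f_+=-\tfrac{iN}{\sqrt3}(H+W)a_-\Phi_-^0+\OS(N^{-0.005}),\qquad f_-=-\tfrac{iN}{\sqrt3}\overline{(H+W)}a_+\Phi_+^0+\OS(N^{-0.005}).
\]
The remainders include $N^{-0.1}\partial_tr_{k^\pm}$. Following Lemma \ref{modes}, we require $\dot a_\pm=\pi_\pm f_\pm$ and $r_{k^\pm}=iN^{0.1}\mathsf G_\pm f_\pm$; the latter has size $N^{-0.105}$. We evaluate $\pi_\pm f_\pm$ by Lemma \ref{long}(v) and \eqref{Hloc}. The coefficient of the cubic terms is
\[
\frac N{\sqrt3}\cdot\frac{2M\rho}3\cdot\frac{\ell}{\sqrt2N}\cdot\frac J2=\Gamma,
\]
and we obtain \eqref{ode} with $\cR=\OS(N^{-0.005})$.

All these bounds are multilinear, so $\mathcal T$ and $\cR$ have Lipschitz constant $\la N^{-c}$ in $(a,r)$. They do not involve $\sigma$, and their values up to time $t$ depend only on their arguments up to time $t$. We update $a$ by inverting the linearization at $a^\sigma$, as in Lemma \ref{odelem}; the quadratic remainder is $O(\Gamma|a-a^\sigma|^2)$. This is the required contraction. Starting from $(a^\sigma,0)$, finitely many steps leave a negligible error and involve finitely many harmonics.

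Properties (i)--(iii) now follow from the ansatz, since $\|G\|\la N^{-0.25}$, $\|\langle\xi\rangle\widehat G\|_{L^1}\la N^{-0.03}$ and $\rho\ell b\la N^{-1.01}$. In (ii), $\Pi$ consists of the harmonics with $[k]=\pm1$, cut off at $|\eta|=\sqrt N$. Note that $|a_+^\sigma|\le N^{-1}$ for $t\geq\tau$ if $\sigma\neq0$.

For (iv), we claim that for every iterate and every $t_0\in(\frac12t_+,t_+)$ with $\Gamma t_0$ fixed, the harmonics with $k_2\neq0$ are negligible in the half-plane $(x-X)\cdot\e\le-\sqrt2Nt_0$. For short harmonics this means that they are negligible for $t\ge t_0$. The claim holds initially, since $\varphi$ and $h$ vanish for $t\geq\frac12t_+$. A product with $k_2\neq0$ has a factor with $k_2\ne0$. For $k\neq0$, the operator $\cD_k$ propagates at speed $O(M)$ in the variable $x$. Finally, the linearization of \eqref{ode} at $a^0$ is diagonal for $t\geq\frac12t_+$, and $a_-$ is solved backward from $a_-(1)=0$. So the claim is preserved, and it implies (iv).
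\end{proof}

\subsection{Virial-type estimate}
The decay of the pump leaves a definite trace on the first moment of the mass.

\begin{lem}\label{virial}
If two amplifiers satisfy $\sD(0)\le N^{-195}$, then for $0\le t\le1$ we have $|\delta\int U^2\dd x|\le N^{-190}$ and
\[
\delta\int(x-X)U^2\dd x=\frac{24\Gamma b}{J}\,\e\int_0^t\big(|a_-^{\widetilde\sigma}|^2-|a_-^\sigma|^2\big)\dd t'+O(bN^{-c/2}).
\]
\end{lem}
\begin{proof}
By \eqref{Ueq}, the mass is constant up to $N^{-195}$, and
\[
\frac d{dt}\int(x-X)U^2\dd x=-(\nabla\omega(D)U,U)+\tfrac23(1,0)\int U^3\dd x+O(N^{-190}).
\]
The cubic term is $\la N^{-0.71}$. The long harmonics contribute the constant $(\nabla\omega(D)G,G)$ to the quadratic term, up to $N^{-0.51}$. The short ones contribute $2V\sum_{[k]=1}\|u_k\|^2$, up to $N^{-0.9}$. To compute this sum, consider
\[
\mathcal A=\sum_{[k]\neq0}[k]\big((\xi^k+D)_1^{-1}u_k,u_k\big).
\]
By \eqref{prof}, $\dot{\mathcal A}$ is a multiple of $\iint(\frac12\su^2+F\su)(\partial_{\theta_+}+\partial_{\theta_-})\su\dd\theta\dd z=0$. On the other hand,
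\[
\xi_1^+\mathcal A=2\sum_{[k]=1}\|u_k\|^2+2\Big(\frac{\xi_1^+}{\xi_1^-}-1\Big)\rho\ell b\,\big(|a_-|^2+O(N^{-0.03})\big),
\]
and $\xi_1^+/\xi_1^--1=\frac{2M}{\sqrt3N}(1+O(M/N))$. Hence the derivative of the first moment equals
\[
-(\nabla\omega(D)G,G)-\xi_1^+\mathcal AV+\tfrac{24}J\Gamma b|a_-|^2\e+O(N^{-0.5}).
\]
We subtract the two identities and use Proposition \ref{block}(iii) at $t=0$.
\end{proof}

\section{Non-uniqueness results}\label{S5}
We proceed by induction on $j\geq0$. At stage $j$, unprimed symbols refer to level $j$ and primed symbols to level $j+1$. We use $R=N_j^{0.0001}$ at both levels. There is no amplifier at level $0$, so $U=S=0$ at stage $0$.

The datum is built as $u_0^{(j)}=u_*+f_1+\dots+f_j$, with $u_0^{(-1)}=u_0^{(0)}=u_*$. Each $f_i$ is defined at stage $i$, by applying $P_{>\lambda_i/2}P_{\le N_i^2}$ to a function of norm at most $N_i^{-0.2}$ supported in $|x-X_i|\le2N_i^{100.5}$. Thus $u_0^{(j-1)}$ is $N_{j-1}^2$-smooth with constants independent of $j$. It has no spectrum in $|\xi|\le2N^{-99}$, and it is negligible for $|x|\geq N$.

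\subsection{Coupling of two consecutive levels}
Given parameters $(\sigma,\sigma')$, we look for amplifiers $U,U'$ whose external fields are determined by
\begin{equation}\label{couple}
\begin{gathered}
\cN(w)=S+S',\qquad w(0)=u_0^{(j-1)},\\
F=\chi(t/\tau)P_{\le N^{-99}}w,\qquad F'=\chi(t/\tau)P_{\le N'^{-99}}w .
\end{gathered}
\end{equation}
Here $S'$ is extended by zero to earlier times. We write $Y=w+U$.

\begin{lem}\label{env}
Let $S,S'$ be as in Proposition \ref{block}(i). Then $w$ exists on $[t_-,2\tau]$, is $(j-1)$-admissible and $N_{j-1}^2$-smooth, and satisfies:
\begin{itemize}
\item[(i)] $\sup_{t'\le t}\|\delta w\|\le N\sup_{t'\le t}\|\delta S+\delta S'\|$ for $t\geq0$;
\item[(ii)] $\|xw\|\le N$, and $\|\partial_t^lP_{\le\mu}w\|\la R^l\mu^2$ for $\mu\le N^{-99}$;
\item[(iii)] $P_{>\mu}w$ is negligible on $|x-X|\le|X|/4$ for $N^{-99.5}\le\mu\le N^{-99}$, and the same holds with $N',X'$ in place of $N,X$.
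\end{itemize}
\end{lem}
\begin{proof}
On this interval $\cG\lesssim1$ for $n=j-1$. We apply Corollary \ref{approx} with $\Lambda=N_{j-1}^2$. If $j=0$ we take $Z=u^{(-1)}$. If $j\geq1$ we take the function $Y$ of the previous stage, with the reference parameters of \eqref{fj} below. It has datum $u_0^{(j-1)}$, and residual $O(N^{-199})$ by \eqref{Yeq}. This gives $w$. A second application, with $Z=w$ and $\Lambda=N_{j-1}^4$, gives (i).

The first bound in (ii) follows from \eqref{weight}. The equation gives $\|\partial_t^lw\|\la R^l$, since $N_{j-1}^4\le R$. The second bound then follows from Duhamel's formula, because the Fourier transforms of $S$, $S'$ and $\partial_1w^2$ are $\la|\xi|$.

For (iii), note that $|w|\le N^{-98}$ on $|x-X|\le|X|/3$, by (ii). The kernel of $e^{it\omega(D)}P_{>\mu}P_{\le N}$ is negligible for $|x|\geq N^{100}$. Hence the datum and the sources do not contribute to $P_{>\mu}w$ on this ball. Moreover, $P_{>\mu}(w^2)=P_{>\mu}\big(P_{>\mu/8}w\cdot(w+P_{\le\mu/8}w)\big)$. Thus the $L^2$-norm of $P_{>\mu}w$ on a ball is at most $N^{-90}$ times that of $P_{>\mu/8}w$ on a slightly larger ball, uniformly in time. Iterating proves the claim. The argument at level $j+1$ is the same.
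\end{proof}

By (ii), $F$ and $F'$ are external fields. By (i) and Proposition \ref{block}, the simultaneous iteration for $U$ and $U'$ is a contraction. So \eqref{couple} has a solution, which depends continuously on $\sigma\neq0$, being a finite iterate. By (iii), $wU=FU$ and $wU'=F'U'$ for $t\le\tau$. Therefore
\begin{equation}\label{Yeq}
\cN(Y)=S'\quad\text{on }[-t_+,\tau],\qquad \cN(Y+U')=0\quad\text{on }[0,\tau].
\end{equation}
Each stage adds at most $2N_j^{-0.02}$ to the norm of $g$ in the definition of admissibility, so $K$ can be kept fixed.

For two choices of parameters, (i) and Proposition \ref{block}(iii) give
\begin{equation}\label{diff}
\|\delta w\|\le N^{-150}\sD+N'^{-150}\sD',\quad |\delta\cR|\lesssim N^{-c/2}\sD+N'^{-150}\sD',\quad |\delta\cR'|\lesssim N'^{-c/2}\sD'+\sD .
\end{equation}
We use a reference seed and a set of larger seeds,
\[
\sigma_j^0=N_{j+1}^{-1000},\qquad \Sigma_j=\{\sigma\in\mathbb C:N_{j+1}^{-800}\le|\sigma|\le N_{j+1}^{-100}\}.
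\]
We always take $\sigma'\in\Sigma_{j+1}\cup\{\sigma_{j+1}^0\}$, so that $T_{\sigma'}<\tau'\ll t_+$.

Let $j\geq1$, and let $\mathcal M(\sigma,\sigma')=a_-(t_-)$ be the initial signal at level $j$. It essentially determines the datum. Indeed, Lemma \ref{odelem}(i) gives $\sD\lesssim|\delta\mathcal M|+N'^{-150}\sD'$ on $[0,t_+]$. We insert this in the last inequality of \eqref{diff} and apply Lemma \ref{odelem}(ii) at level $j+1$, to obtain
\begin{equation}\label{data}
\sD(0)+\sD'(0)+\|\delta Y(0)\|\lesssim|\delta\mathcal M|+N_{j+2}^{-100}.
\end{equation}

\subsection{Transmission through the nonlocal tails}
The next result is the link in the cascade. The initial signal which keeps the pump at level $j$ from decaying depends on when the pump at level $j+1$ decays.

\begin{prop}\label{trans}
For $\sigma'\in\Sigma_{j+1}$, the number $\Delta=\mathcal M(0,\sigma')-\mathcal M(0,\sigma^0_{j+1})$ satisfies $N'^{-709}\le|\Delta|\le N'^{-149}$.
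\end{prop}
\begin{proof}
We compare the solutions with parameters $(0,\sigma_{j+1}^0)$ and $(0,\sigma')$. Since $\sD'\lesssim1$, Lemma \ref{odelem}(iii) and \eqref{diff} give $\sD+\|\delta Y\|\lesssim N'^{-150}$. This proves the upper bound. Suppose that $|\Delta|<N'^{-709}$.

\emph{Step 1: duality.} Let $Y_*=\frac12P_{\le N^2}(Y+\widetilde Y)$. On $[0,t_+]$, solve
\[
\partial_t\psi=i\omega(D)\psi-Y_*\partial_1\psi,\qquad \psi(t_+)=\operatorname{Re}\big(ie^{i\theta_-}P_{\le\sqrt N}\Phi_-^0\big).
\]
Then $\phi=\partial_1\psi$ solves the equation linearized at $Y_*$. The function $(x-X)\phi$ solves the same equation with source $-\nabla\omega(D)\phi+(1,0)Y_*\phi$. Proposition \ref{stab}, with $n=j$ and $\cG\lesssim1$, gives
\[
\|\psi\|+\|\phi\|_{H^2}+\|(x-X)\phi\|_{H^1}\le N^{10},
\]
and $N^{-10}\phi$ is $N^2$-smooth. By Proposition \ref{block}(iv), at time $t_+$ neither $Y$ nor $\widetilde Y$ has frequencies close to $\pm\xi^-$ near $z=0$. Thus $(\delta Y,\psi)$, $\int Y_*\phi$ and $\mathsf p:=\int xY_*\phi$ vanish at $t_+$. By \eqref{Yeq} and \eqref{data},
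\begin{equation}\label{Psmall}
\mathcal P:=\int_0^{t_+}(\delta S',\psi)\dd t=-(\delta Y(0),\psi(0))=O(N'^{-708}).
\end{equation}

\emph{Step 2: multipole expansion.} Let $\varrho=\delta(\frac12U'^2+F'U')$, so that $\delta S'=-\partial_1P_{\le\lambda'}\varrho$. Duhamel's formula for $\phi$ gives
\begin{equation}\label{Pform}
\mathcal P=\iint_{0<t<t'<t_+}\big(\varrho(t),\,e^{i(t-t')\omega(D)}\partial_1P_{\le\lambda'}(Y_*\phi)(t')\big)\dd t\dd t'.
\end{equation}
By \eqref{data}, Lemma \ref{virial} applies at level $j+1$. Set
\[
\mathsf m(t)=\frac{12\Gamma'b'}{J}\int_0^t\kappa_0(\Gamma't'-3)\big(|a_-^{\sigma'}|^2-|a_-^{\sigma_{j+1}^0}|^2\big)\dd t'.
\]
The cutoff changes the integral by $O(N'^{-100})$. The function $\mathsf m$ vanishes for $t\le0$ and is nondecreasing. For $t\geq\tau'$ we have $\mathsf m(t)\sim\mathsf m(t_+)$ and $b'\lesssim\mathsf m(t)\la b'$. The lemma says that $\int\varrho=O(N'^{-190})$ and that $\mathsf p':=\int(x-X')\varrho=\mathsf m\e+O(b'N'^{-c/2})$.

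Since $\|\cN(Y_*)\|\le N'^{-198}$, we also have $\int Y_*\phi=O(N'^{-190})$. The second moments of $\varrho$ about $X'$ and of $Y_*\phi$ about $0$ are at most $N'^3$. Hence, for $|\xi|\le2\lambda'$,
\[
e^{iX'\cdot\xi}\widehat\varrho=-i\xi\cdot\mathsf p'+O(N'^{-190}),\qquad \widehat{Y_*\phi}=-i\xi\cdot\mathsf p+O(N'^{-190}),\qquad |\mathsf p|\le N^{112}.
\]
We insert $e^{i(t-t')\omega}=1+i(t-t')\omega+O(|\xi|^4)$ in \eqref{Pform}. The last term contributes $O(N'^{-890})$.

The first term contributes $\iint(\delta S'(t),Y_*\phi(t'))$. Here $\delta S'$ is concentrated near $X'$ and $|\delta S'|\le N'^{-399}$. Near $X'$, the frequencies of $Y_*$ above $N'^{-99.5}$ are negligible, by Lemma \ref{env}(iii). The iteration in that proof then shows the same for $\phi$ above $N'^{-99}$. By Duhamel's formula, the remaining frequencies of $Y_*$ and $\phi$ have norm at most $N'^{-197}$. So this term is $O(N'^{-790})$.

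For the middle term, recall that the kernel of $|\nabla_x|$ is $-\frac1{2\pi}|x|^{-3}$ away from $0$. The cutoff $P_{\le\lambda'}$ changes it negligibly at $X'$, as $\lambda'|X'|=N'$. Let
\[
\mathbf d=\nabla(\e\cdot\nabla)\partial_1^2|x|^{-3}\big|_{x=(1,0)}=(240\sqrt2,-30),\qquad \mathbf d\cdot\e=310 .
\]
Set $f(t)=\frac12\int_0^t(t-t')^2\mathsf m(t')\dd t'$ and $f_*=f(t_+)\geq N'^{-0.49}$. Then $f=\OS(f_*)$ on $[t_-,t_+]$, and $f\gtrsim f_*$ on the support of $\varphi$. Altogether, for an absolute constant $C_2\neq0$,
\begin{equation}\label{Pmain}
\mathcal P=C_2N'^{-707}\Big(\int_0^{t_+}\dot f\,\mathbf d\cdot\mathsf p\dd t+O(f_*/N)\Big).
\end{equation}
The linearized virial identity reads
\[
\mathbf d\cdot\dot{\mathsf p}=(\mathcal Q(Y_*),\psi)+O(N'^{-190}),\qquad \mathcal Q(v)=\partial_1\big(\mathbf d\cdot\nabla\omega(D)v-\mathbf d_1v^2\big).
\]
The weighted bounds for $w$ and $\phi$ allow us to replace $Y_*$ by $U$, with an error $N^{-80}$. Since $f(0)=0$ and $\mathsf p(t_+)=0$, the integral in \eqref{Pmain} equals $-\mathcal I+O(f_*/N)$, where $\mathcal I=\int_0^{t_+}f\,(\mathcal Q(U),\psi)\dd t$.

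\emph{Step 3: evaluation of $\mathcal I$.} We solve forward in time the linearization of \eqref{prof} at $\su$, with $F$ frozen, with the source $f\mathcal Q(\su)$, and with zero data. Call the resulting function $Z$. It solves the equation linearized at $Y_*$ with source $f\mathcal Q(U)$, up to $f_*N^{-80}$. Thus $\mathcal I=(Z(t_+),\psi(t_+))+O(f_*/N)$.

To construct $Z$, note that \eqref{prof} is invariant under $u_k\mapsto e^{i[k]\gamma}u_k$. We subtract $i[k]\gamma(t)u_k$ from the $k$-th harmonic of $Z$, where $\dot\gamma=f\xi_1^+\,\mathbf d\cdot V$ and $\gamma(0)=0$. This does not affect the pairing with $\psi(t_+)$. For $[k]=1$, the source becomes
\[
if(\mathbf d\cdot V)(\xi^k_1-\xi_1^+)u_k+\OS(f_*\sqrt\rho\,N/b).
\]
For $k=k^-$ the coefficient is $-i\Theta f$, with $\Theta=\frac23M\,\mathbf d\cdot V\sim N^{1.53}$. For $k=k^+$ it vanishes.

In the variables $(a,r)$, every other source has size at most $f_*N^{1.49}$. Indeed, $N/b=N^{1.48}$, and $\mathsf G_\pm$ produces $N^{0.1}\ell^2\Theta$. The guide contributes $RN^{1.005}b^{-2}\cE/N=RN^{1.455}$, and the other long waves $R^2N^{0.005}M^2$. The non-resonant harmonics gain the factor $1/\Omega_k(0)$.

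The estimates in the proof of Proposition \ref{block} therefore produce $Z$. Its amplitudes agree, up to $\OS(N^{-c}\Theta f_*)$, with the first variation of the solution $a^0$ of \eqref{ode}, $\cR=0$, under the addition of $-i\Theta fa_-$ to $\dot a_-$. The perturbed system preserves $|a_+|^2+|a_-|^2=1$, and $\zeta=a_-/a_+$ solves $\dot\zeta=\Gamma\zeta+h(1+\zeta^2)-i\Theta f\zeta$. Hence the variation of $a_-(t_+)$ is
\[
-i\Theta\int_0^{t_+}\exp\Big(\int_t^{t_+}(\Gamma+2h\tan\varphi)\Big)f\tan\varphi\dd t .
\]
This number is purely imaginary, of modulus $\gtrsim\delta_0\Theta f_*/\Gamma$. Consequently $|\mathcal I|\gtrsim\delta_0\sqrt\rho\,\ell b\,\Theta f_*/\Gamma\geq f_*$. Now \eqref{Pmain} gives $|\mathcal P|\geq N'^{-707.5}$, which contradicts \eqref{Psmall}.
\end{proof}

\subsection{Control of parameters}
For $j\geq1$, we define the next piece of the datum from the solution with the reference parameters:
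\begin{equation}\label{fj}
f_j=P_{>\lambda/2}P_{\le N^2}\big(\chi((x-X)/N^{100.5})U(0)\big),\qquad (\sigma,\sigma')=(\sigma_j^0,\sigma_{j+1}^0).
\end{equation}
It differs negligibly from $U(0)$. We set $\mathfrak s_j(\sigma^0_{j+1})=\sigma_j^0$.

\begin{lem}\label{match}
For every $\sigma'\in\Sigma_{j+1}$ there is $\mathfrak s_j(\sigma')\in\Sigma_j$ such that the solution with parameters $(\mathfrak s_j(\sigma'),\sigma')$ satisfies $\|Y(0)-u_0^{(j)}\|_{H^4}\le N_{j+2}^{-99}$.
\end{lem}
\begin{proof}
Compare the parameters $(\sigma,\sigma')$ and $(0,\sigma')$. Lemma \ref{odelem}(iii) at level $j+1$ gives $\sD'(t)\lesssim\sD(\max(t,t_+))$. By \eqref{diff}, part (ii) of that lemma then applies at level $j$, with $\se=0$. With $c_0=\exp(-\int_{-2}^0\kappa_0)$ and $\delta_0$ small, we obtain
\[
|\mathcal M(\sigma,\sigma')-\mathcal M(0,\sigma')-c_0\sigma|\le\tfrac14c_0|\sigma|.
\]
The same holds with $\sigma^0_{j+1}$ in place of $\sigma'$. Thus
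\[
\Delta_*:=\mathcal M(\sigma_j^0,\sigma_{j+1}^0)-\mathcal M(0,\sigma')=-\Delta+O(N'^{-1000}).
\]
By Proposition \ref{trans}, the disc $|c_0\sigma-\Delta_*|\le\frac12|\Delta_*|$ lies in $\Sigma_j$. The continuous map
\[
\sigma\mapsto\sigma-c_0^{-1}\big(\mathcal M(\sigma,\sigma')-\mathcal M(\sigma_j^0,\sigma_{j+1}^0)\big)
\]
sends this disc into itself, so it has a fixed point by Brouwer's theorem. At this point $\delta\mathcal M=0$, and \eqref{data} gives the result.
\end{proof}

\subsection{Proof of non-uniqueness}
Let $j\geq0$ and $\sigma'\in\Sigma_{j+1}\cup\{\sigma_{j+1}^0\}$. Take the solution of \eqref{couple} with $\sigma=\mathfrak s_j(\sigma')$; for $j=0$ there is no $\sigma$. Let $u^{(j)}=u^{(j)}[\sigma']$ be the exact solution of \eqref{Sh} with the smooth datum $(Y+U')(0)$.

\begin{prop}\label{exact}
The solution $u^{(j)}$ exists on $[0,T]$. It is $(j+1)$-admissible and $N'^2$-smooth, with $\|xu^{(j)}\|\le N'^{103}$. Moreover,
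\begin{align}
\|u^{(j)}-Y-U'\|_{H^4}&\le N_{j+3}^{-1}&&\text{on }[0,\tau],\label{short}\\
\|u^{(j)}[\sigma']-u^{(j-1)}[\sigma]-U'\|_{H^4}&\le N'^{-70}&&\text{on }[0,T].\label{step}
\end{align}
\end{prop}
\begin{proof}
Estimate \eqref{short} follows from \eqref{Yeq} and Corollary \ref{approx}, with $\Lambda=N'^2$, $\se\le N_{j+4}^{-1}$ and $\cG\le N_{j+2}^{C_1}$.

We claim that $\|Y-u^{(j-1)}[\sigma]\|_{H^4}\le N'^{-95}$ on $[0,\tau]$. For $j=0$ this follows from Lemma \ref{env}(i). For $j\geq1$, let $Y^-+\widetilde U$ be the approximate solution of stage $j-1$ that defines $u^{(j-1)}[\sigma]$. Here $\widetilde U$ is an amplifier of level $j$ with the same parameter $\sigma$. Its field is $P_{\le N^{-99}}Y^-$, because the amplifier of level $j-1$ has no such frequencies. By \eqref{Yeq}, $\cN(Y^-)=\widetilde S$. By Lemma \ref{match} or \eqref{fj}, $Y^-(0)$ is within $N'^{-99}$ of $w(0)$. As $\|S'\|\le N'^{-199}$, Corollary \ref{approx} yields
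\[
\sup_{t'\le t}\|w-Y^-\|\le N\Big(\sup_{t'\le t}\|S-\widetilde S\|+N'^{-99}\Big),\qquad 0\le t\le\tau.
\]
By Proposition \ref{block}(iii), Lemma \ref{odelem}(iii) applies to $U$ and $\widetilde U$ with $\se=N'^{-98}$. Hence $\|Y-Y^--\widetilde U\|\le N'^{-97}$ on $[0,\tau]$. These functions are $N$-smooth, so the claim follows from \eqref{short} at stage $j-1$. This proves \eqref{step} on $[0,\tau]$, with the bound $N'^{-94}$.

On $[\tau,T]$ we use the $(j+1)$-admissible function $Z=u^{(j-1)}+U'$. By the weighted bound for $u^{(j-1)}$, its residual
\[
\cN(Z)=\partial_1\big((u^{(j-1)}-F')U'\big)-S'
\]
is at most $N'^{-90}$ in $H^4$. The pumps of levels $j$ and $j+1$ have already decayed, so $\cG\le N^{C_1}\le N'$ by \eqref{C1}. Corollary \ref{approx} now gives existence, smoothness and \eqref{step}. Admissibility follows from \eqref{step} and Proposition \ref{block}(ii), and the weighted bound from \eqref{weight}.
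\end{proof}

\begin{proof}[Conclusion of the proof of Theorem \ref{main}]
It suffices to treat $\frac12\le s<0.505$. Let $\delta=\frac12(0.505-s)$. By Proposition \ref{block}(i), $u_0=u_*+\sum_{j\geq1}f_j$ converges in $H^s$. Also $\|u_0-u_*\|_{H^s}\le\sum N_j^{-\delta}$, which is as small as we wish. By Lemma \ref{match}, $u^{(j)}[\sigma'](0)\to u_0$ in $H^s$, for any choice of the parameters $\sigma'$. By \eqref{step},
\begin{equation}\label{cauchy}
\sup_{[0,T]}\|u^{(j)}[\sigma']-u^{(j-1)}[\mathfrak s_j(\sigma')]\|_{H^s}\le N_{j+1}^{-\delta}.
\end{equation}
Thus $u^{(j)}[\sigma_{j+1}^0]$ converges in $C([0,T];H^s)$ to a solution $u$ with datum $u_0$.

Next, choose any $\sigma_{j+1}\in\Sigma_{j+1}$ for each $j$. For fixed $i$, the family $\{u^{(i)}[\sigma]:\sigma\in\Sigma_{i+1}\}$ is bounded in $C^1([0,T];H^2)$ and has bounded weighted norms. It is therefore precompact in $C([0,T];H^s)$. By \eqref{cauchy}, the sequence $u^{(j)}[\sigma_{j+1}]$ is then totally bounded. A subsequence converges to a solution $\widetilde u$ with datum $u_0$. This proves (i).

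Finally, fix $i\geq1$ and let $t_i=T_{\sigma_i^0}$, so that $t_i\downarrow0$. Project at time $t_i$ onto the frequencies $|\xi-\xi_i^+|\le\sqrt{N_i}$, and iterate \eqref{step}. The solution $u^{(i-2)}$ is negligible at these frequencies, and the levels above $i$ have norm $O(N_{i+1}^{-0.2})$. So the projection of $u^{(j)}$, for $j\geq i$, has norm $\sqrt{\rho_i\ell_ib_i}\,(|a_+(t_i)|+o(1))$, where $a_+$ is the pump of level $i$.

In the first sequence the parameter of level $i$ is $\sigma_i^0$, and $|a_+(t_i)|\geq\frac12$. In the second it belongs to $\Sigma_i$, and $a_+(t_i)=o(1)$. Passing to the limit, $\|u(t_i)-\widetilde u(t_i)\|\geq N_i^{-1}$. This proves (ii).
\end{proof}

{\footnotesize
\begin{thebibliography}{99}
\bibitem{CP} M. P. Coiculescu and S. Palasek, Non-uniqueness of smooth solutions of the Navier--Stokes equations from critical data, arXiv:2503.14699.
\bibitem{Dicke} R. H. Dicke, Coherence in spontaneous radiation processes, \emph{Phys. Rev.} 93 (1954), 99--110.
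\bibitem{GMPR} N. Gismondi, K. Ma, M. Pathak and A. F. Radu, Non-unique solutions to the periodic gKdV equation, arXiv:2606.06916.
\bibitem{Grenier} E. Grenier, On the nonlinear instability of Euler and Prandtl equations, \emph{Comm. Pure Appl. Math.} 53 (2000), 1067--1091.
\bibitem{HLRRW} J. Hickman, F. Linares, O. Ria\~no, K. Rogers and J. Wright, On a higher dimensional version of the Benjamin--Ono equation, \emph{SIAM J. Math. Anal.} 51 (2019), 4544--4569.
\bibitem{HQSZ} T. Y. Hou, X. Qin, P. Song and W. Zhang, A viscous cascade construction of nonunique Leray--Hopf solutions to the unforced 3D Navier--Stokes equations, arXiv:2611.06117.
\bibitem{Kato} T. Kato, On the Cauchy problem for the (generalized) Korteweg--de Vries equation, \emph{Adv. Math. Suppl. Stud.} 8 (1983), 93--128.
\bibitem{KLV} R. Killip, T. Laurens and M. Vi\c{s}an, Sharp well-posedness for the Benjamin--Ono equation, \emph{Invent. Math.} 236 (2024), 999--1054.
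\bibitem{Kinoshita} S. Kinoshita, Global well-posedness for the Cauchy problem of the Zakharov--Kuznetsov equation in 2D, \emph{Ann. Inst. H. Poincar\'e C} 38 (2021), 451--505.
\bibitem{KT} H. Koch and N. Tzvetkov, Nonlinear wave interactions for the Benjamin--Ono equation, \emph{Int. Math. Res. Not.} (2005), 1833--1847.
\bibitem{MR} A. J. M\'endez and O. Ria\~no, A monotonicity formula for the fractional Laplacian and instability results for the Shrira equation, arXiv:2509.14870.
\bibitem{Schippa} R. Schippa, On the Cauchy problem for higher dimensional Benjamin--Ono and Zakharov--Kuznetsov equations, \emph{Discrete Contin. Dyn. Syst.} 40 (2020), 5189--5215.
\bibitem{Shrira} V. I. Shrira, On the subsurface waves in the oceanic upper mixed layer, \emph{Dokl. Akad. Nauk SSSR} 308 (1989), 732--736.
\bibitem{Simon} B. Simon, Semiclassical analysis of low lying eigenvalues. I. Non-degenerate minima: asymptotic expansions, \emph{Ann. Inst. H. Poincar\'e Sect. A} 38 (1983), 295--308.
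\bibitem{Vishik} M. Vishik, Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid. Part I, arXiv:1805.09426.
\end{thebibliography}
}
\end{document}
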